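\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\tr}{tr}

\newcommand{\ol}{\overline}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calX}{\mathcal{X}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}

\title[Detecting the derived categories of gentle algebras]{The
Auslander--Reiten translation detects \\ the derived categories of
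gentle algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\maketitle

We work over an algebraically closed field $k$ of arbitrary
characteristic. Categories and functors are $k$-linear, gradings
are indexed by $\bbZ$, and $D$ is the graded dual. We write $\bbN$
for the set of nonnegative integers. Gentle algebras, graded or
not, are always finite dimensional.

\section*{Introduction}

The gentle algebras of Assem and Skowro\'nski~\cite{AS} are defined
by a short list of conditions on a quiver with relations, and their
derived categories are among the few which are known in detail.
Bekkert and Merklen~\cite{BM} classified the indecomposable objects,
and Schr\"oer and Zimmermann~\cite{SZ} proved that being gentle is a
derived invariant. Haiden, Katzarkov, and Kontsevich~\cite{HKK} and
Lekili and Polishchuk~\cite{LP} showed that the perfect derived
categories of smooth graded gentle algebras are partially wrapped
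Fukaya categories of surfaces. Opper, Plamondon, and
Schroll~\cite{OPS} gave a surface model for every graded gentle
algebra, and these models led to derived equivalence
classifications~\cite{APS, JSW, Opper1}. All of these results start
from a gentle algebra or from a surface. They do not say which
property of a triangulated category is responsible for the presence
of the surface. We show that it is the form of the Auslander--Reiten
translation $\tau$.

The almost split triangles of perfect complexes over a gentle
algebra were computed by Bobi\'nski~\cite{Bobinski}. According to
his result, $\tau^{-1}$ fixes the band complexes and modifies a
string complex at its two ends. In~\cite{OPS} this was interpreted
as a rotation of the ends of a curve along the boundary. Both cases
are covered by one formula, which mentions neither strings nor
curves: there are nonzero objects $N_1$, \ldots, $N_r$, $r \geq 1$,
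such that for each object $X$ the evaluation map fits into a
triangle
\begin{equation} \label{eq_star} \tag{$*$}
\bigoplus_{m = 1}^r \Hom^* (N_m, X) \otimes_k N_m \to X \to
\tau^{-1} X \to .
\end{equation}
For the Kronecker algebra, whose derived category is that of the
projective line, one may take for $N_1$ and $N_2$ the structure
sheaves of two points. Thus~\eqref{eq_star} is a noncommutative way
of asking for a reduced anticanonical divisor on a curve.

Our purpose is to prove the converse. \emph{Let $E$ be a dg algebra
which is finite dimensional, or smooth and proper, and assume that
$\per E$ is connected. Then $\per E$ has almost split triangles and
satisfies~\eqref{eq_star} if and only if $E$ is derived Morita
equivalent to a graded gentle algebra.} Nothing is assumed about the
objects $N_m$, about the representation type, or about the existence
of t-structures or exceptional objects. It even suffices to know the
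consequence of~\eqref{eq_star} for the dimensions of morphism
spaces. The full statement is in Section~\ref{sect_main}.

One application concerns the relative Calabi--Yau structures of Brav
and Dyckerhoff~\cite{BD}, who constructed such structures on the
Fukaya categories of framed surfaces. We obtain a converse: a
connected smooth and proper category which is Calabi--Yau of
dimension one relative to a nonzero functor to $(\per k)^r$ is a
partially wrapped Fukaya category of a surface. In particular, there
are only countably many such categories. As another application we
prove that the perfect derived category of each graded gentle
algebra has a unique dg enhancement, although the algebra itself need
not be intrinsically formal (see~\cite{Opper2} for intrinsic
formality).

Formulas of type~\eqref{eq_star} are known in several forms, and we
claim no novelty for this direction. Besides~\cite{Bobinski, OPS} we
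mention the twists along exceptional cycles of Broomhead,
Pauksztello, and Ploog~\cite{BPP} (see also~\cite{GZ}), and Gnedin's
factorization of the Serre functor of a gentle order~\cite{Gnedin},
which involves a sign automorphism similar to ours. In the opposite
direction, Opper~\cite{Opper1} studies surface-like categories, but
there the surface and the correspondence between curves and objects
belong to the axioms. The classifications of noncommutative curves
with Serre duality in~\cite{RVdB, vanRoosmalen} start from a
hereditary abelian category. We know of no earlier result which
constructs a gentle algebra from a condition on the Serre functor.

The proof has three steps. A dimension count shows that each
indecomposable object has either two ends or none, and that
endomorphism algebras become gentle after one discards the morphisms
which are invisible at the ends. We think of these morphisms as
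crossings. The main step is to find a generator without crossings.
On a given surface this is done by surgery on curves
(compare~\cite{Page}). We have no surface, so we carry out the
surgery with mapping cones, and its termination rests on the fact,
familiar from model theory, that a constructible relation cannot
order an infinite set. Finally, a relative version of Kadeishvili's
obstruction argument shows that a suitable generator without
crossings is formal.

Section~\ref{sect_prelim} fixes the terminology, and
Section~\ref{sect_gentle} derives~\eqref{eq_star} for graded gentle
algebras. The three steps occupy Sections~\ref{sect_arcs},
\ref{sect_generator}, and~\ref{sect_formality}. They are combined in
Section~\ref{sect_main}, which also contains the applications.

Our references for dg and $A_\infty$-algebras are~\cite{Keller,
Lefevre}, and for twisted complexes~\cite{Seidel}.

\section{Preliminaries on dg algebras and their perfect modules}
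\label{sect_prelim}

For an object $G$ of a triangulated category $\calT$ we denote by
$\thick G$ the smallest thick subcategory containing $G$. We call
$G$ a generator if $\thick G = \calT$. The category $\calT$ is
connected if it is nonzero and is not a product of two nonzero
triangulated categories. We put $\Hom^* (X, Y) := \bigoplus_{n \in
\bbZ} \Hom (X, Y [n])$ and $h (X, Y) := \dim \Hom^* (X, Y)$. The
homogeneous elements of $\Hom^* (X, Y)$ are also called morphisms.

For a dg algebra $E$, let $\per E$ be the thick subcategory generated
by $E$ in the derived category of right dg $E$-modules. Graded
algebras are dg algebras with zero differential. We call $E$ and
$E'$ derived Morita equivalent if $E'$ is quasi-isomorphic to $\REnd
(P)$ for a generator $P$ of $\per E$. Recall that $E$ is proper if
its total cohomology is finite dimensional, and smooth if it is
perfect as a bimodule. We say that $E$ \emph{has a resolution} if it
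is quasi-isomorphic to $\REnd (G)$, where $G \in \per \tilde{E}$ for
a smooth and proper dg algebra $\tilde{E}$. In this case we identify
$\per E$ with $\thick G$. Smooth and proper dg algebras obviously
have resolutions. By a theorem of Orlov~\cite[Section~2]{Orlov}, so
do all finite dimensional dg algebras.

Assume that $E$ is proper. Then $\per E$ is a Krull--Schmidt
category. An object $G$ is basic if it is a direct sum of
indecomposable objects, no two of which are isomorphic up to shift.
If there are $n$ of them, then $\End^* (G)$ modulo its radical is
$k^n$. The category $\per E$ has almost split triangles if and only
if it has a Serre functor $S$, and then $\tau = S
[-1]$~\cite{RVdB}.

Given objects $N_1, \ldots, N_r$ of $\per E$, we put
\[
V_m (X) := \Hom^* (N_m, X) \qquad \text{and} \qquad V (X) :=
\bigoplus_{m = 1}^r V_m (X),
\]
and we denote by $\Theta X$ the cone of the evaluation map
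$\bigoplus_m V_m (X) \otimes_k N_m \to X$. Thus~\eqref{eq_star}
means that $\Theta X \simeq \tau^{-1} X$. A sequence $N_1, \ldots,
N_r$, $r \geq 1$, of nonzero objects of a thick subcategory $\calT$
is called a \emph{boundary} of $\calT$ if
\begin{equation} \label{eq_boundary}
h (\Theta X, Y) = h (Y, X) \qquad \text{for all $X, Y \in \calT$}.
\end{equation}
By Serre duality, \eqref{eq_star} implies~\eqref{eq_boundary}.

\begin{lemma} \label{lemma_bimodule}
Let $E$ be proper, $N_1, \ldots, N_r \in \per E$, and let $\Omega$
be the cone of the bimodule map $E \to \bigoplus_m \End_k (N_m)$
given by the action. Then $\Theta X \simeq \RHom_E (\Omega, X) [1]$
for each $X \in \per E$.
\end{lemma}

\begin{proof}
The cohomology of $N_m$ is finite dimensional. Hence $\End_k (N_m)$
is quasi-isomorphic to the bimodule $D N_m \otimes_k N_m$, and
\[
\RHom_E (\End_k (N_m), X) \simeq V_m (X) \otimes_k N_m.
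\]
Under this isomorphism the map to $\RHom_E (E, X) = X$ is the
evaluation.
\end{proof}

\begin{lemma} \label{lemma_size}
Let $E$ be smooth and proper, $R$ a generator of $\per E$, and $L
\in \bbN$. There exists $n \in \bbN$ such that each $X \in \per E$
with $h (R, X) \leq L$ is a direct summand of an iterated extension
of at most $n$ shifts of $R$.
\end{lemma}

\begin{proof}
Since $E$ is smooth, $R$ is a strong generator~\cite{Lunts}. By the
ghost lemma~\cite{Rouquier} there exists $d$ such that each
composition of $d$ maps annihilated by $\Hom^* (R, -)$ vanishes. Put
$X_0 := X$, and let $X_{j + 1}$ be the cone of the evaluation map
$\Hom^* (R, X_j) \otimes_k R \to X_j$. Then $h (R, X_{j + 1}) \leq
(1 + h (R, R)) h (R, X_j)$, and the composition $X \to X_d$ is zero.
Thus $X$ is a direct summand of its fiber, which is an iterated
extension of $\sum_{j < d} h (R, X_j)$ shifts of $R$.
\end{proof}

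\section{Graded gentle algebras} \label{sect_gentle}

We use the description of gentle algebras by glued triangular
matrices. Let $H$ be a finite set which is a disjoint union of
totally ordered sets $H_1$, \ldots, $H_r$. Whenever we write $x <
y$, it is understood that $x$ and $y$ belong to the same $H_m$. Fix
an involution $x \mapsto \ol{x}$ of $H$ without fixed points and
integers $|x|$, $x \in H$. Let $\Sigma$ be the product of $r$ matrix
algebras with the matrix units $e_{y x}$, $x, y \in H_m$, where
$e_{y x}$ has degree $|y| - |x|$. The elements
\[
e_x := e_{x x} + e_{\ol{x} \, \ol{x}} \quad (x \in H) \qquad
\text{and} \qquad e_{y x} \quad (x < y)
\]
span a graded subalgebra $A$ of $\Sigma$, and $\dim A = \frac{1}{2}
\dim \Sigma$. The algebras obtained in this way are exactly the
graded gentle algebras. The sets $H_m$ correspond to the maximal
paths, supplemented by trivial paths so that each vertex is visited
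twice (see~\cite[Section~1]{OPS} and~\cite{BurbanDrozd}).

If $x$ is not maximal, then we denote its successor by $x^+$ and put
$a_x := e_{x^+ x}$ and $s (x) := \ol{x^+}$. The elements $a_x$ are
the arrows of $A$, and the relations are $a_{s (x)} a_x = 0$,
whenever both arrows exist. The partially defined map $s$ is
injective. We call its cycles the \emph{holes} of $A$. They
correspond to the oriented cycles with full relations. A hole of
length one is given by an element $x$ with $x^+ = \ol{x}$.

\begin{proposition} \label{prop_gentle}
If $A$ is a nonzero graded gentle algebra, then $\per A$ has almost
split triangles and satisfies~\eqref{eq_star}.
\end{proposition}

\begin{proof}
We may assume that all $H_m$ are nonempty. Let $N_m := e_{z z}
\Sigma$, where $z$ is the maximal element of $H_m$. Then $\Sigma
\simeq \bigoplus_m \End_k (N_m)$ as bimodules. The kernel of the
surjection $e_z A \to N_m$ is $a_w A$ if $z = s (w)$, and is zero if
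there is no such $w$. The kernel of $e_w A \to a_w A$ is described
in the same way, with $w$ in place of $z$. Since $s$ is not defined
at $z$, the sequence $z$, $s^{-1} (z)$, \ldots\ terminates. Thus
$N_m$ is perfect. Dually, $D N_m$ is a perfect left module.

Choose a diagonal matrix $\varepsilon \in \Sigma$ with entries
$\varepsilon_x = \pm 1$ such that $\varepsilon_{\ol{x}} = -
\varepsilon_x$. The form $(b, c) \mapsto \tr (\varepsilon b c)$ is
nondegenerate on $\Sigma$ and vanishes on $A \times A$. Comparing
dimensions, we get an isomorphism $\Sigma / A \simeq D A$ of right
modules. It is an isomorphism of bimodules once the left action on
$D A$ is twisted by the automorphism $\sigma$ of $A$ which fixes all
$e_x$ and satisfies
\[
\sigma (e_{y x}) = (-1)^{|y| - |x|} \varepsilon_x \varepsilon_y
e_{y x}.
\]
The first factor comes from the sign rule for the left action on $D
A$. It follows that $D A$ is perfect on both sides. Hence the derived
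tensor product with $D A$ is a Serre functor of $\per A$, whose
inverse is $\RHom_A (D A, -)$. By Lemma~\ref{lemma_bimodule},
$\Theta X$ is the twist of $\tau^{-1} X$ by $\sigma$.

It remains to see that twisting by $\sigma$ does not change the
isomorphism class of an indecomposable perfect module.
By~\cite[Section~2 and Appendix~B]{OPS} (by~\cite{BM} for the
trivial grading) such a module is a string or a band complex. This
means that it is a direct sum of modules $e_x A [n] \otimes_k k^d$
placed at the vertices of a line or of a cycle. The differential has
one component for each edge, given by some $e_{y x}$, $x < y$, and
an invertible matrix. Of two edges meeting at $e_x A$, one involves
$x$ and the other $\ol{x}$. The twist multiplies the components by
signs. For a line the signs are removed by rescaling the summands,
and the same holds for a cycle if their product is $1$. For a cycle
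with $l$ vertices the factors $\varepsilon_x \varepsilon_y$ have
product $(-1)^l$. Along an edge the shift changes by $\pm (1 - |y| +
|x|)$, and these changes add up to zero. Hence the factors
$(-1)^{|y| - |x|}$ also have product $(-1)^l$.
\end{proof}

\section{Arcs and their ends} \label{sect_arcs}

In this section $\tilde{E}$ is a proper dg algebra and $\calT$ is a
thick subcategory of $\tilde{\calT} := \per \tilde{E}$ with a
boundary $N_1, \ldots, N_r$. The case $\calT = \tilde{\calT}$ is
allowed.

A morphism $f$ in $\tilde{\calT}$ is \emph{interior} if $V (f) = 0$.
The interior morphisms span an ideal $I^*$, and we put $i (X, Y) :=
\dim I^* (X, Y)$. Let $X, Y \in \calT$. By applying $\Hom^* (-, Y)$
to the triangle defining $\Theta X$ we see that $h (\Theta X, Y)$ is
the sum of the dimensions of the kernel and the cokernel of
\[
\Hom^* (X, Y) \to \bigoplus_m \Hom_k (V_m (X), V_m (Y)).
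\]
Consequently, \eqref{eq_boundary} can be rewritten as
\begin{equation} \label{eq_count}
h (X, Y) + h (Y, X) - 2 i (X, Y) = \sum_m \dim V_m (X) \cdot \dim
V_m (Y).
\end{equation}
In particular,
\begin{equation} \label{eq_symmetry}
i (X, Y) = i (Y, X) \qquad \text{for all $X, Y \in \calT$}.
\end{equation}

An object $X$ of $\calT$ is called \emph{closed} if $V (X) = 0$, an
\emph{arc} if it is indecomposable and not closed, and
\emph{embedded} if $i (X, X) = 0$. The identity of a closed object
is interior, so embedded objects are direct sums of arcs.

For an arc $X$ and each $m$, choose a homogeneous basis of $V_m (X)$
adapted to a composition series of this graded $\End^* (X)$-module.
We call the chosen vectors the \emph{ends} of $X$. Any given nonzero
homogeneous vector of $V_m (X)$ may be taken as one of the ends.

\begin{lemma} \label{lemma_structure}
Each arc has exactly two ends. Let $G$ be a basic direct sum of
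arcs, and let $H_m$ be the set of those ends of its summands which
lie in $V_m (G)$. There are unique total orders on the sets $H_m$
such that the image of
\[
\End^* (G) \to \Sigma := \prod_m \End_k (V_m (G))
\]
is the graded gentle algebra of Section~\ref{sect_gentle}, where the
involution exchanges the two ends of each summand.
\end{lemma}

\begin{proof}
For $X = Y$ the left hand side of~\eqref{eq_count} is even. Hence
$\dim V (X)$ is even for each $X \in \calT$, and $\dim V (X) \geq 2$
if $X$ is an arc. The same formula shows that the image $A$ of
$\End^* (G)$ has dimension $\frac{1}{2} \sum_m v_m^2$, where $v_m :=
\dim V_m (G)$.

Choose a composition series of each graded $\End^* (G)$-module $V_m
(G)$. Its factors are one dimensional. Its terms are direct sums of
their intersections with the spaces $V_m (X)$, where $X$ runs over
the $n$ summands of $G$. Take ordered homogeneous bases compatible
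with these series and decompositions. Then $A$ is contained in the
span of the strictly triangular matrices and the $n$ projections
onto the spaces $V (X)$. Since $2 n \leq \sum_m v_m$, we get
\[
\dim A \leq \tfrac{1}{2} \sum_m (v_m^2 - v_m) + n \leq \tfrac{1}{2}
\sum_m v_m^2 = \dim A.
\]
Thus $\dim V (X) = 2$ for each summand $X$, and $A$ is the whole
span.

Taking $G = X$ we see that $V_m (X)$ has only one composition
series. It is therefore induced by the series of $V_m (G)$, and the
ends can serve as the above bases. The orders are unique, since for
$x \neq y$ we have $x < y$ if and only if $e_{y x} \in A$.
\end{proof}

The last remark also shows that the orders are compatible with
passing to direct summands of $G$. If $G$ is basic and embedded,
then we identify $\End^* (G)$ with the gentle algebra of the lemma
and speak of the ends and the holes of $G$.

\begin{lemma} \label{lemma_adapted}
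Let $C \in \calT$ and $L = \bigoplus_m L_m$ for graded subspaces
$L_m$ of $V_m (C)$. There is a decomposition $C = \bigoplus_j C_j$
into indecomposable objects such that $L = \bigoplus_j (L \cap V
(C_j))$.
\end{lemma}

\begin{proof}
We may ignore the closed summands and write $C = \bigoplus_Y Y
\otimes_k K_Y$, where $Y$ runs over the summands of a basic direct
sum of arcs and the $K_Y$ are graded vector spaces. Then $V_m (C) =
\bigoplus_{y \in H_m} y \otimes K_y$, where $K_y := K_Y$ for an end
$y$ of $Y$. Let $L_y \subset K_y$ be the space of the $y$-components
of those vectors of $L_m$ whose components at all $x < y$ vanish.
Lifting homogeneous bases of the spaces $L_y$ to $L$, we find a map
$\nu$ of degree zero which sends each $y \otimes K_y$ into
$\bigoplus_{z > y} z \otimes K_z$ and satisfies $L = (1 + \nu)
(\bigoplus_y y \otimes L_y)$. By Lemma~\ref{lemma_structure}, $\nu$
is induced by a radical endomorphism of $C$. After applying an
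automorphism of $C$ we may thus assume that $L = \bigoplus_y y
\otimes L_y$. Now choose a homogeneous basis of each $K_Y$ which
contains bases of both $L_y$ and $L_{\ol{y}}$.
\end{proof}

By a \emph{smoothing} of an arc $X$ we mean the term $C$ of a
triangle
\begin{equation} \label{eq_smoothing}
X' \xrightarrow{u} C \xrightarrow{v} X'' \xrightarrow{f} X' [1],
\end{equation}
where $X'$ and $X''$ are shifts of $X$ and $f$ is nonzero and
interior. An arc has a smoothing if and only if it is not embedded.
The second part of the next lemma reflects the fact that a crossing
of curves can be smoothed in two ways.

\begin{lemma} \label{lemma_smoothing}
Let $C$ be a smoothing of an arc $X$.
\begin{enumerate}
\item
The object $C$ is a direct sum of two arcs and a closed object. For
each $R \in \tilde{\calT}$ we have $i (R, C) \leq 2 i (R, X)$. If a
shift of $X$ is a direct summand of $R$, then $h (R, C) < 2 h (R,
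X)$.

\item
Let $Z$ be an arc which is a direct summand of $C$. There is a
smoothing $W_1 \oplus W_2$ of $X$ such that, for both $j = 1$ and $j
= 2$, the objects $X$, $Z$, and $W_j$ are up to shift and order the
terms of a triangle.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In~\eqref{eq_smoothing} the map $V (u)$ is injective and $V (v)$
is surjective, so $\dim V (C) = 4$. Since $V (u)$ is injective, a
morphism $\psi$ is interior whenever $u \psi$ is. Hence the sequence
\[
I^* (R, X') \to I^* (R, C) \to I^* (R, X'')
\]
is exact, which gives the first inequality. The second one holds
since $\Hom^* (R, f) \neq 0$.

(2) Apply Lemma~\ref{lemma_adapted} to the image of $V (u)$. We
obtain $C = Z_1 \oplus Z_2$ such that $Z_1 \simeq Z$ and the
projection $\pi$ of $C$ onto $Z_1$ preserves this image. Note that
$Z_2 \neq 0$. Let $u_j$ and $v_j$ be the components of $u$ and $v$,
and let $W_j$ be the cone of $u_j$. The triangle for $j = 1$ is
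given. The octahedral axiom for the composition $X' \to C \to Z_2$
yields a triangle $Z_1 \to X'' \to W_2 \to Z_1 [1]$. Next, $u$ is
the composition of the diagonal $X' \to X' \oplus X'$ with $u_1
\oplus u_2$. The octahedral axiom for this composition shows that
$W_1 \oplus W_2$ is the cone of $g := v_1 u_1 = v \pi u$.

The morphism $g$ is interior by the choice of $\pi$. Suppose that $g
= 0$. Then $\pi u = u e$ for some $e \in \End (X')$, that is, $u_1
(1 - e) = 0$ and $u_2 e = 0$. One of $e$ and $1 - e$ is invertible,
so $u_j = 0$ for some $j$. Then $v_j$ is a split monomorphism, hence
an isomorphism, and $f = 0$. This contradiction shows that $W_1
\oplus W_2$ is a smoothing.
\end{proof}

\section{The existence of an embedded generator}
\label{sect_generator}

We keep the notation of Section~\ref{sect_arcs}. In this section we
assume in addition that $\tilde{E}$ is smooth, and that $\calT$ is
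connected and has a generator. The objects of $\calT$ will be
measured against generators of the larger category $\tilde{\calT}$.
Note that~\eqref{eq_symmetry} is available only inside $\calT$.

\begin{lemma} \label{lemma_finite}
Let $R$ be a generator of $\tilde{\calT}$ and $L \in \bbN$. Up to
isomorphism and shift there are only finitely many arcs $X$ with $i
(R, X) \leq L$.
\end{lemma}

\begin{proof}
Suppose that there is an infinite family of such arcs, pairwise
nonisomorphic up to shift. We may assume that, for a fixed $m$, each
member $X$ has an end $x \in V_m (X)$. If $X'$ is another member,
with the chosen end $x'$, then by Lemma~\ref{lemma_structure}
exactly one of the conditions
\begin{equation} \label{eq_order}
x' \in \Hom^* (X, X') \, x, \qquad x \in \Hom^* (X', X) \, x'
\end{equation}
holds. We show that these conditions are constructible.

We have $h (R, X) \leq L + 2 \dim V (R)$. Choose a minimal
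$A_\infty$-model of the dg category with the objects $R$ and $N_m$.
By Lemma~\ref{lemma_size}, each $X$ is a direct summand of a twisted
complex $C = (\bigoplus_{j = 1}^n R [d_j], \delta)$, where $n$ is
bounded and $\delta$ is a strictly triangular matrix over $\End^*
(R)$. Passing to an infinite subfamily, we fix $n$ and the parities
of the $d_j$. Now forget the gradings. The complexes of morphisms
from $C$ to $C'$ and from $N_m$ to $C$ then have fixed finite
dimensional underlying spaces. Their differentials $\mu_1$ and the
composition $\mu_2$ are given by fixed polynomial expressions in
$\delta$ and $\delta'$. These expressions are finite because the
matrices are strictly triangular.

Represent $x \in V_m (X) \subset V_m (C)$ by a cocycle $\xi$. Each
member of the family gives a point $(\delta, \xi)$ of a fixed affine
space. The first condition in~\eqref{eq_order} holds if and only if
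there exist $\varphi$ and $\eta$ such that
\[
\mu_1 (\varphi) = 0 \qquad \text{and} \qquad \mu_2 (\varphi, \xi) =
\xi' + \mu_1 (\eta).
\]
By Chevalley's theorem these equations define a constructible
relation $Q$ on the affine space. Different members give different
points, since only one of the conditions~\eqref{eq_order} holds. We
thus have an infinite set $F$ of points such that each pair of
distinct points of $F$ belongs to exactly one of $Q$ and the
opposite relation $Q^{\mathrm{op}}$.

Let $Z$ be an irreducible component of positive dimension of the
closure of $F$. The pairs of distinct points of $F \cap Z$ are dense
in $Z \times Z$. Hence one of $Q$ and $Q^{\mathrm{op}}$ meets $Z
\times Z$ in a dense subset, and by symmetry both do. Being
constructible, they contain a common nonempty open subset of $Z
\times Z$. It contains a pair of distinct points of $F$, a
contradiction.
\end{proof}

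Next we define cutting along an embedded object $P \in \calT$. Let
$R \in \tilde{\calT}$. A homogeneous basis of $I^* (R, P)$ gives an
interior map $a_R \colon R \to P_R$, where $P_R$ is a direct sum of
shifts of $P$. Each interior morphism from $R$ to a direct sum of
shifts of $P$ factors through $a_R$. We define $R^\sharp$ by the
triangle
\[
P_R [-1] \xrightarrow{c_R} R^\sharp \xrightarrow{b_R} R
\xrightarrow{a_R} P_R.
\]
Then $V (c_R)$ is injective, $V (b_R)$ is surjective, and $\thick (P
\oplus R^\sharp) = \thick (P \oplus R)$. If $i (R, P) = 0$, then
$R^\sharp = R$.

\begin{lemma} \label{lemma_cut}
For $R \in \tilde{\calT}$ and $X \in \calT$ we have
\[
i (R^\sharp, P) = 0, \qquad i (P, X^\sharp) = 0, \qquad \text{and}
\qquad i (R^\sharp, X^\sharp) \leq i (R, X).
\]
\end{lemma}

\begin{proof}
Let $\varphi \in I^* (R^\sharp, P)$. Since $P$ is embedded, $\varphi
c_R = 0$, so $\varphi = \psi b_R$. The morphism $\psi$ is interior,
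because $V (b_R)$ is surjective. Hence it factors through $a_R$, and
$\varphi = 0$. This proves the first equality. As $X^\sharp \in
\calT$, the second one follows by~\eqref{eq_symmetry}.

By the second equality, each $\varphi \in I^* (R^\sharp, X^\sharp)$
satisfies $\varphi c_R = 0$. As above it follows that the map
\[
I^* (R, X^\sharp) \to I^* (R^\sharp, X^\sharp), \qquad \chi \mapsto
\chi b_R,
\]
is surjective. It suffices to show that it vanishes on the kernel of
the map $I^* (R, X^\sharp) \to I^* (R, X)$, $\chi \mapsto b_X \chi$.
If $b_X \chi = 0$, then $\chi = c_X \chi'$, and $\chi'$ is interior
because $V (c_X)$ is injective. Thus $\chi'$ factors through $a_R$,
and $\chi b_R = 0$.
\end{proof}

A pair $(P, R)$ is called \emph{admissible} if $P$ is an embedded
object of $\calT$, $R$ is a generator of $\tilde{\calT}$, and $i (R,
P) = 0$. Given such a pair, we call $\ell (X) := i (R, X)$ the
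length of $X \in \calT$, and we put
\[
\calC := \{ X \in \calT \mid i (P, X) = 0 \}.
\]
All morphisms to or from a closed object are interior. Hence a
closed object of length $0$ is zero. For the same reason, and
by~\eqref{eq_symmetry}, a closed object in $\calC$ is orthogonal on
both sides to $\thick P$.

An admissible pair is \emph{saturated} if each embedded arc of
length $0$ in $\calC$ belongs to $\thick P$. If an arc $Y$ violates
this condition, then $(P \oplus Y, R)$ is admissible again. By
Lemma~\ref{lemma_finite}, finitely many such steps make the pair
saturated, and they do not change $R$.

\begin{lemma} \label{lemma_reduction}
Let $(P, R)$ be saturated. For $l \in \bbN$, let $\calU_l$ be the
thick subcategory generated by $P$, the embedded arcs in $\calC$ of
length at most $l$, and the closed objects of length less than $l$.
Then each arc $X \in \calC$ belongs to $\calU_{\ell (X)}$. In
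particular, if $\ell (X) = 0$, then $X \in \thick P$.
\end{lemma}

\begin{proof}
The second claim follows from the first one, since $\calU_0 = \thick
P$. Fix $L \in \bbN$. Let $F$ be the direct sum of representatives
up to shift of the arcs of length at most $L$, which exists by
Lemma~\ref{lemma_finite}. Put $\lambda (Y) := (\ell (Y), h (F, Y))$
and order $\bbN^2$ lexicographically. We treat the arcs $X \in
\calC$ of length at most $L$ by induction on $\lambda (X)$.

Put $l := \ell (X)$. We may assume that $X$ is not embedded. By
Lemma~\ref{lemma_smoothing}(1), each smoothing $C$ of $X$ belongs to
$\calC$ and satisfies $\lambda (C) < 2 \lambda (X)$.

\emph{Case 1: some smoothing of $X$ has a direct summand $Z$ which
is an arc in $\thick P$.} Take $W_1$ and $W_2$ from
Lemma~\ref{lemma_smoothing}(2), and choose $j$ with $\lambda (W_j) <
\lambda (X)$. A closed direct summand of $W_j$ lies in $\calC$, so
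it is orthogonal to $Z$ on both sides. The triangle formed by $X$,
$Z$, and $W_j$ shows that it is a direct summand of a shift of $X$,
hence it is zero. Thus $W_j$ is a direct sum of arcs, which belong
to $\calU_l$ by induction. Consequently, $X \in \calU_l$.

\emph{Case 2: there is no such smoothing.} Take any smoothing of
$X$. One of its two arcs, say $Z$, satisfies $\lambda (Z) < \lambda
(X)$, so $Z \in \calU_l$. Since $Z \notin \calU_0$, we have $l > 0$.
By induction all arcs of length $0$ in $\calC$ belong to $\thick P$.
Therefore each arc which is a direct summand of a smoothing of $X$
has positive length.

Take $W_1$ and $W_2$ for $Z$. It suffices to show that one of them
belongs to $\calU_l$. We number them so that $\lambda (W_1) <
\lambda (X)$. Then $W_1 \in \calU_l$ by induction, unless $W_1$ has
a closed direct summand of length $l$. In the latter case $\ell
(W_1) = l$ and no arc is a direct summand of $W_1$. Then $\ell (W_2)
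\leq l$, and $W_2$ contains both arcs of the smoothing $W_1 \oplus
W_2$. They have positive length, so each indecomposable direct
summand of $W_2$ has length less than $l$. Hence $W_2 \in \calU_l$.
\end{proof}

\begin{proposition} \label{prop_generator}
The category $\calT$ has an embedded generator.
\end{proposition}

\begin{proof}
Consider the triples $(P, R, \calX)$, where $(P, R)$ is admissible
and $\calX$ is a finite family of objects which together with $P$
generates $\calT$. Such triples exist, for example with $P = 0$. The
weight of a triple is the multiset of the nonzero lengths of the
members of $\calX$. We compare two weights by the multiplicity of
the largest integer at which they differ. This is a well-order, so
we can fix a triple of minimal weight.

Enlarge $P$ so that $(P, R)$ becomes saturated. Then cut along the
new $P$, and replace each $X \in \calX$ by the indecomposable direct
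summands of $X^\sharp$. Since $R^\sharp = R$, the lengths of these
summands add up to at most $\ell (X)$ by Lemma~\ref{lemma_cut}.
Thus the weight is still minimal. Now the members of $\calX$ are
indecomposable and lie in $\calC$. Those of length $0$ belong to
$\thick P$, and we discard them.

Suppose that some $X \in \calX$ is an arc. By
Lemma~\ref{lemma_reduction} it lies in the thick subcategory
generated by $P$, embedded objects $Y_1, \ldots, Y_t \in \calC$, and
finitely many closed objects of length less than $\ell (X)$.
Replacing $X$ by these closed objects, we obtain a family $\calX'$
of smaller weight. Together with $P$ and $Y_1, \ldots, Y_t$ it
generates $\calT$.

If $t > 0$, then we cut along the embedded object $P_1 := P \oplus
Y_1$. We replace $(P, R)$ by $(P_1, P_1 \oplus R^\sharp)$, each $X'
\in \calX'$ by $X'^\sharp$, and $Y_1, \ldots, Y_t$ by $Y_2^\sharp,
\ldots, Y_t^\sharp$. By Lemma~\ref{lemma_cut} the new pair is
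admissible and the lengths of the members of $\calX'$ do not grow.
By the same lemma each $Y_j^\sharp$ is embedded and satisfies $i
(P_1, Y_j^\sharp) = 0$. Thus we are in the same situation with $t -
1$ in place of $t$. After $t$ steps we arrive at a triple of smaller
weight, a contradiction.

Consequently, all members of $\calX$ are closed objects in $\calC$.
Hence $\calT$ is the product of $\thick P$ and the thick subcategory
generated by $\calX$. The latter consists of closed objects, so it
does not contain $N_1$. As $\calT$ is connected, $\calT = \thick P$.
\end{proof}

\section{Formality} \label{sect_formality}

In this section $E$ is a proper dg algebra and $N_1, \ldots, N_r$ is
a boundary of $\calT := \per E$. No resolution is needed here. The
cohomology of the dg endomorphism algebra of a basic embedded
generator is gentle, but this dg algebra need not be formal. For
instance, three of the summands may form a triangle. We therefore
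begin by improving the generator.

\begin{proposition} \label{prop_holes}
If $\calT$ has an embedded generator, then it has a basic embedded
generator all of whose holes have length one.
\end{proposition}

\begin{proof}
Consider the embedded generators with the least number of
indecomposable summands. They are basic. Among them consider those
with the largest number of holes of length one. Suppose that one of
these has a longer hole. Choose such a generator $P$ and a hole
$\Gamma$ of $P$ whose length $n \geq 2$ is as small as possible.

We claim that there is $y \in \Gamma$ such that $\ol{y} \notin
\Gamma$ and $\{ \ol{y} \}$ is not a hole. Indeed, let $w$ be the
maximal element of a nonempty set $\Gamma \cap H_m$, and put $y := s
(w)$. Then $\ol{y} = w^+ \notin \Gamma$. If $\{ \ol{y} \}$ were a
hole, then $y = \ol{y}^+ > w$, contrary to the choice of $w$.

Put $z := y^+$. Let $Y$ and $Z$ be the summands of $P$ with the ends
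$y$ and $z$, respectively. They are different, since $n \geq 2$.
After shifting $Y$ we have a triangle
\[
Y \xrightarrow{a} Z \xrightarrow{b} X \xrightarrow{c} Y [1], \qquad
a := e_{z y}.
\]
We will replace $Y$ by $X$.

\emph{Step 1: $i (P, X) = 0$.} Let $\varphi \in I^* (P, X)$. Then $c
\varphi = 0$, so $\varphi = b \psi$. The image of $V (\psi)$ lies in
the kernel of $V (b)$, which is $k z$. Hence $\psi$ is a linear
combination of the elements $e_{z w}$ with $w \leq y$. They all
factor through $a$, and $\varphi = 0$.

As $P$ is a generator, it follows that $X$ has no nonzero closed
direct summand. Since $\dim V (X) = 2$, it is an arc. It is not a
shift of a summand of $P$, for otherwise $Y$ or $Z$ could be omitted
from $P$. Thus Lemma~\ref{lemma_structure} applies to $P \oplus X$.
We choose the ends $x$ and $\ol{x}$ of $X$ so that $V (b) \ol{z} =
x$ and $V (c) \ol{x} = \ol{y}$. Then $\ol{z} < x$ and $\ol{x} <
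\ol{y}$.

\emph{Step 2: no end of $P$ lies strictly between $\ol{z}$ and $x$,
or strictly between $\ol{x}$ and $\ol{y}$.} Let $w$ be an end of
$P$. If $w > \ol{z}$, then $e_{w \ol{z}} \, a = 0$, so $e_{w \ol{z}}
= p b$ for a morphism $p$ from $X$ to $P$. Then $V (p) x = w$, hence
$x < w$. If $w < \ol{y}$, then $a e_{\ol{y} w} = 0$, so $e_{\ol{y}
w} = c p$ for a morphism $p$ from $P$ to $X$. Then $\ol{x}$ occurs
in $V (p) w$, hence $w < \ol{x}$.

In particular, neither end of $X$ lies between $y$ and $z$, since
this would force $z = \ol{y}$.

\emph{Step 3: $X$ is embedded.} Let $\varphi \in I^* (X, X)$. We
have $i (X, P) = 0$ by Step~1 and~\eqref{eq_symmetry}. Thus $c
\varphi = 0$ and $\varphi = b \psi$, where $V (\psi)$ is a linear
combination of the elements $e_{z w}$ with $w \in \{ x, \ol{x} \}$
and $w < z$. Each such $w$ satisfies $w < y$. Hence $V (\psi) = V (a
\psi')$ for some $\psi'$. Since $i (X, Z) = 0$, we get $\psi = a
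\psi'$ and $\varphi = 0$.

Replacing $Y$ by $X$ we thus obtain an embedded generator $P'$ with
as many summands as $P$. Its ordered sets of ends are obtained by
inserting $x$ in the gap after $\ol{z}$, inserting $\ol{x}$ in the
gap before $\ol{y}$, and deleting $y$ and $\ol{y}$. Write $\Gamma =
(y_1, \ldots, y_n)$, where $y_1 = y$ and $y_{j + 1} = s (y_j)$. Then
$y_2 = \ol{z}$ and $y_n^+ = \ol{y}$, so the two gaps are those
following $y_2$ and $y_n$. Neither $\{ y \}$ nor $\{ \ol{y} \}$ is a
hole, hence each hole of length one of $P$ is a hole of $P'$.

If $n = 2$, then $x$ and $\ol{x}$ are neighbors, and $P'$ has one
more hole of length one. If $n \geq 3$, then none of $y_j$, $2 \leq
j \leq n$, and none of $y_j^+ = \ol{y_{j + 1}}$, $2 \leq j < n$, is
deleted, because $\ol{y} \notin \Gamma$. Hence $(x, y_3, \ldots,
y_n)$ is a hole of $P'$ of length $n - 1 \geq 2$. Both cases
contradict the choice of $P$ and $\Gamma$.
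\end{proof}

We will locate the obstructions to formality in the Hochschild
cohomology with coefficients in $\Sigma / A$ rather than in $A$.

\begin{lemma} \label{lemma_HH}
Let $A \subset \Sigma$ be a graded gentle algebra all of whose holes
have length one. For $n \geq 2$ the component of internal degree $1
- n$ of $\HH^n (A, \Sigma / A)$ vanishes.
\end{lemma}

\begin{proof}
We saw in the proof of Proposition~\ref{prop_gentle} that $\Sigma /
A$ is dual to a bimodule $A'$ obtained from $A$ by twisting the
action of the arrows by signs. We have to show that $\HH_n (A, A')$
vanishes in internal degree $n - 1$. We use the minimal bimodule
resolution of the quadratic monomial algebra $A$~\cite{Bardzell}.
The $n$-th term of the resulting complex has a basis consisting of
the pairs $(a_1 \cdots a_n, p)$ with the following properties: the
$a_j$ are arrows, each $a_j a_{j + 1}$ is a relation, $p$ is a
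nonzero and possibly trivial path, and $a_1 \cdots a_n p$ is an
oriented cycle. The differential sends this pair to
\[
\pm (a_1 \cdots a_{n - 1}, a_n p) \pm (a_2 \cdots a_n, p a_1).
\]
Thus the complex is a direct sum of subcomplexes indexed by the
oriented cycles up to rotation. Let $\omega$ be a cycle which occurs
in a term with $n \geq 2$.

Assume first that each two cyclically consecutive arrows of $\omega$
form a relation. Then $\omega$ runs around a hole, so $\omega = a^l$
for a loop $a$, and $n = l$ or $n = l - 1$. Let $d$ be the degree of
$a$. If $l d = n - 1$, then $l (1 - d) = 1$ in the first case and $l
(1 - d) = 2$ in the second one. Both contradict $n \geq 2$.

Otherwise, since $p$ contains no relation, the relations in $\omega$
form a single block. That is, up to rotation $\omega = b_1 \cdots
b_t q$, where $t \geq 2$, each $b_j b_{j + 1}$ is a relation, and
$b_t q b_1$ is a nonzero path. The subcomplex of $\omega$ then has
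exactly four basis elements: the pair $(b_1 \cdots b_t, q)$ and the
pairs obtained from it by moving $b_1$, $b_t$, or both to the second
entry. It has the form $0 \to k \to k^2 \to k \to 0$ with both inner
maps nonzero, hence it is exact.
\end{proof}

\begin{proposition} \label{prop_formal}
Let $P \in \calT$ be a basic embedded object all of whose holes have
length one. Then $\REnd (P)$ is quasi-isomorphic to the graded
gentle algebra $A := \End^* (P)$.
\end{proposition}

\begin{proof}
The complexes $\RHom (N_m, P)$ are left dg modules over $\REnd (P)$.
Passing to minimal models, we get an $A_\infty$-structure
$(\mu_n)_{n \geq 2}$ on $A$ and $A_\infty$-module structures on the
spaces $V_m (P)$. The latter amount to an $A_\infty$-morphism
$(\varphi_n)_{n \geq 1}$ from $(A, \mu)$ to the graded algebra
$\Sigma = \prod_m \End_k (V_m (P))$. Here $\varphi_1$ is the
inclusion and $\varphi_n$ has degree $1 - n$.

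Let $n \geq 2$ and assume that $\varphi_j = 0$ for $2 \leq j < n$.
For $3 \leq j \leq n$ the morphism equation with $j$ arguments reads
$\varphi_1 \mu_j = 0$, so $\mu_j = 0$. The equation with $n + 1$
arguments reads $\partial \varphi_n = \pm \varphi_1 \mu_{n + 1}$,
where $\partial$ is the Hochschild differential. Thus $\varphi_n$
induces a cocycle with values in $\Sigma / A$. By
Lemma~\ref{lemma_HH},
\[
\varphi_n = \chi + \partial \psi
\]
for maps $\chi \colon A^{\otimes n} \to A$ and $\psi \colon
A^{\otimes (n - 1)} \to \Sigma$ of degree $1 - n$.

We transport the algebra structure along the $A_\infty$-isomorphism
whose components are the identity and $\pm \chi$. Then we transport
the module structures along the $A_\infty$-isomorphisms whose
components are the identity and $\pm \psi$. For suitable signs this
subtracts $\chi + \partial \psi$ from $\varphi_n$, and it does not
change $\varphi_j$ for $j < n$. Hence we may continue with $n + 1$
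in place of $n$.

Each component of the composition of the algebra isomorphisms
stabilizes after finitely many steps. In the limit we obtain an
$A_\infty$-isomorphism between $(A, \mu)$ and the graded algebra
$A$. Finally, dg algebras which are $A_\infty$-quasi-isomorphic are
quasi-isomorphic (see~\cite{Lefevre}, whose Chapter~3 treats the
units).
\end{proof}

\section{The Auslander--Reiten translation} \label{sect_main}

We can now prove the result announced in the introduction. Recall
that its hypothesis holds for all finite dimensional dg algebras and
for all smooth and proper ones.

\begin{maintheorem}
Let $E$ be a dg algebra which has a resolution, and assume that
$\per E$ is connected. The following conditions are equivalent.
\begin{enumerate}
\item
$E$ is derived Morita equivalent to a graded gentle algebra.

\item
The category $\per E$ has almost split triangles, and there are
nonzero objects $N_1, \ldots, N_r$, $r \geq 1$, such that, for each
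$X \in \per E$, the cone of the evaluation map
\[
\bigoplus_{m = 1}^r \Hom^* (N_m, X) \otimes_k N_m \to X
\]
is isomorphic to $\tau^{-1} X$.

\item
The category $\per E$ has a boundary.
\end{enumerate}
\end{maintheorem}

\begin{proof}
Condition~(2) is invariant under triangle equivalences, so (1)
implies (2) by Proposition~\ref{prop_gentle}. Serre duality shows
that (2) implies~(3). Assume~(3). By
Propositions~\ref{prop_generator} and~\ref{prop_holes}, $\per E$ has
a basic embedded generator $P$ all of whose holes have length one.
By Proposition~\ref{prop_formal}, $\REnd (P)$ is quasi-isomorphic to
a graded gentle algebra.
\end{proof}

Condition~(1) itself implies that $E$ has a resolution, so the
theorem characterizes the derived Morita classes of connected graded
gentle algebras among all dg algebras. We do not know whether (2)
implies (1) for an arbitrary proper $E$. The assumption $r \geq 1$
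cannot be dropped. The derived category of an elliptic curve
satisfies~\eqref{eq_star} with $r = 0$, but its Grothendieck group
is not finitely generated, unlike that of a smooth graded gentle
algebra. The same example shows that it is not enough to bound by
two the number of indecomposable middle terms of the almost split
triangles.

For ordinary algebras no change of the generator is needed. We get a
literal converse of the description of $\tau$ in~\cite{Bobinski},
which contains the theorem of Schr\"oer and Zimmermann quoted in the
introduction.

\begin{corollary}
A basic connected finite dimensional algebra $A$ is gentle if and
only if $\calK^b (\proj A)$ has almost split triangles and
satisfies~\eqref{eq_star}.
\end{corollary}

\begin{proof}
One implication is Proposition~\ref{prop_gentle}. Conversely,
by~\eqref{eq_star} each interior endomorphism of $A$ factors through
$\tau^{-1} A$. Since $\Hom (\tau^{-1} A, A) \simeq D \Hom (A, A [1])
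= 0$, the object $A$ is embedded. Now use
Lemma~\ref{lemma_structure}.
\end{proof}

The hypothesis of the next corollary is part of the nondegeneracy
condition for a right Calabi--Yau structure of dimension one on a
functor from $\per E$ to $(\per k)^r$, in the sense of~\cite{BD}.

\begin{corollary}
Let $E$ be a smooth and proper dg algebra with $\per E$ connected.
Let $N_1, \ldots, N_r$, $r \geq 1$, be dg $E$-modules with nonzero
finite dimensional cohomology. If the action map fits into a
triangle
\[
E \to \bigoplus_{m = 1}^r \End_k (N_m) \to D E \to E [1]
\]
in the derived category of bimodules, then $\per E$ is equivalent to
the partially wrapped Fukaya category of a graded surface with
stops.
\end{corollary}

\begin{proof}
Since $E$ is smooth and proper, the modules $N_m$ are perfect and
$\RHom_E (D E, -)$ is the inverse of the Serre functor. By
Lemma~\ref{lemma_bimodule}, condition~(2) of the Main Theorem holds.
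Thus $E$ is derived Morita equivalent to a graded gentle algebra,
which is smooth because $E$ is. The perfect derived category of such
an algebra is a partially wrapped Fukaya category~\cite{HKK, LP}.
\end{proof}

We finish with the uniqueness of enhancements.

\begin{corollary}
Let $A$ be a graded gentle algebra and $E$ an arbitrary dg algebra.
If $\per E$ and $\per A$ are equivalent as triangulated categories,
then $E$ and $A$ are derived Morita equivalent.
\end{corollary}

\begin{proof}
The equivalence shows that $E$ is proper, and we may assume that
$\per A$ is connected. By Propositions~\ref{prop_gentle},
\ref{prop_generator}, and~\ref{prop_holes}, $\per A$ has a boundary
and a basic embedded generator $P$ all of whose holes have length
one. These notions refer only to the triangulated structure, so the
image $P'$ of $P$ in $\per E$ has the same properties. By
Proposition~\ref{prop_formal}, both $\REnd_A (P)$ and $\REnd_E (P')$
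are quasi-isomorphic to $\End^* (P)$.
\end{proof}

\end{document}
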